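\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Scattering for $2d$ wave equations]{Scattering for $2d$ semilinear wave equations\\ with bounded critical norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a semilinear wave equation in $1+2$ dimensions whose nonlinearity is the gradient of a homogeneous potential and has degree $p>5$. The critical space is $\dot H^{s}\times\dot H^{s-1}(\R^2)$ with $s=1-\frac2{p-1}$. We show that every solution that stays bounded in this space is global and scatters. No symmetry and no finiteness of the energy is assumed, and the potential need not have a sign. In particular, the theorem covers both the focusing and the defocusing power nonlinearity.
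\end{abstract}

\maketitle

\section{Introduction}

Consider the Cauchy problem for $u:I\times\R^2\to\R^m$,
\begin{equation}\label{eq}
\begin{split}
&u_{tt}-\Delta u+f(u)=0,\\
&\vec u(0)=(u_0,u_1),
\end{split}
\end{equation}
where $\vec u=(u,u_t)$, $f=\nabla F$, and $F\in C^2(\R^m;\R)$ is positively homogeneous of degree $p+1$. Throughout, $p$ is a real number larger than the conformal power $5$. The main examples are $F(u)=\pm\frac1{p+1}|u|^{p+1}$, which give the defocusing ($+$) and focusing ($-$) equations. Sufficiently regular solutions conserve the energy
\[
E(\vec u)=\int_{\R^2}\Big[\frac12|u_t|^2+\frac12|\nabla u|^2+F(u)\Big]dx .
\]
Set
\[
s=1-\frac2{p-1}\in\Big(\frac12,1\Big),\qquad \ga=2(1-s)\in(0,1),\qquad \HH=\dot H^s\times\dot H^{s-1}(\R^2).
\]
The equation is invariant under
\begin{equation}\label{sym}
u(t,x)\mapsto\la^{s-1}u\Big(\frac t\la,\frac{x-x_0}\la\Big),\qquad \la>0,\ x_0\in\R^2 .
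\end{equation}
These maps preserve the $\HH$ norm of the data and multiply the energy by $\la^{-\ga}$. Thus \eqref{eq} is energy-subcritical, and data in the critical space $\HH$ usually have infinite energy.

The problem is locally well-posed in $\HH$, and small solutions scatter. Large solutions can blow up. If $F$ has a negative minimum on the unit sphere, attained at $\xi$, then $c(T-t)^{-2/(p-1)}\xi$ solves \eqref{eq} for a suitable $c>0$, and cutting off its data produces a blow-up solution in $\HH$. The \emph{critical norm conjecture} asserts that growth of the critical norm is the only obstruction to scattering. In other words, there should be no type-II blow-up, and no solution that stays bounded in $\HH$ without dispersing. We prove this for \eqref{eq}.

\begin{thm}\label{main}
Let $p>5$, and let $u$ be a solution to \eqref{eq} with maximal interval of existence $(T_-,T_+)$. Suppose that
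\begin{equation}\label{bdd}
A:=\sup_{0\le t<T_+}\|\vec u(t)\|_{\HH}<\infty .
\end{equation}
Then $T_+=\infty$,
\[
\|u\|_{L^{3(p-1)/2}([0,\infty)\times\R^2)}\le C(A,F),
\]
and there is a free wave $u_L$ with $\|\vec u(t)-\vec u_L(t)\|_{\HH}\to0$ as $t\to\infty$. The same holds in the negative time direction.
\end{thm}

\begin{rem}
The theorem is conditional on \eqref{bdd}, which cannot be dropped when $F$ takes negative values. We do not decide whether \eqref{bdd} holds automatically in the defocusing case.
\end{rem}

\begin{rem}
The conformal power $p=5$ is not covered. We use $p>5$ to avoid Lorentz boosts in the profile decomposition, and again in Sections \ref{sec:lum} to \ref{sec:rig}.
\end{rem}

\subsection{History of the problem}
The local theory in the critical space is due to Lindblad and Sogge \cite{LS}. The study of solutions with bounded critical norm by concentration compactness and rigidity goes back to Kenig and Merle \cite{KM08,KM10}. For energy-supercritical powers, scattering of such solutions was proved in the defocusing case by Kenig and Merle \cite{KM11}, Killip and Visan \cite{KV11} and Bulut \cite{Bul}, and in the radial focusing case by Duyckaerts, Kenig and Merle \cite{DKM14}.

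For energy-subcritical powers and radial data, Shen \cite{Shen} treated $3<p<5$ in three dimensions, Dodson and Lawrie \cite{DL} the cubic equation in three dimensions, and Rodriguez \cite{Rod} dimensions four and five. For the radial defocusing cubic equation, Dodson \cite{D21} removed the a priori bound. The result closest to ours is that of Dodson, Lawrie, Mendelson and Murphy \cite{DLMM}, who proved the conjecture without symmetry for the defocusing equation in three dimensions with $3<p<5$. The hardest case there is a solution that travels at the speed of light, which they exclude by a Morawetz estimate that needs the defocusing sign.

In two dimensions, large data scattering for the defocusing equation is known for data in weighted energy spaces; see Wei and Yang \cite{WY} and the references there. For the focusing equation with finite energy data, Killip, Stovall and Visan \cite{KSV} showed that the critical norm is unbounded at a finite blow-up time. We know of no earlier scattering theorem in two dimensions under \eqref{bdd} alone, even for radial defocusing solutions. Free waves in the plane decay only like $t^{-1/2}$, and the sharp Huygens principle fails.

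\subsection{Outline of the proof of Theorem \ref{main}}
If the theorem fails, there are \emph{critical elements}: nonzero solutions whose trajectories are precompact in $\HH$ modulo \eqref{sym}. We construct them in Section \ref{sec:cc}, following \cite{KM10,KV10}. At each time, a critical element is small outside some disc, which we call a core.

In Section \ref{sec:lum} we show that every critical element has two cores that are timelike separated. If not, an argument with finite speed of propagation, related to the subluminality argument of \cite{KV11}, shows that the solution keeps a fixed scale and travels at the speed of light. As in \cite{DLMM}, we then use a long-time Strichartz estimate, a tool introduced by Dodson \cite{D12}. We combine it with the flux of energy minus momentum through null planes. This flux is a perfect square in which $F$ does not appear, so the sign of $F$ plays no role.

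In Section \ref{sec:reg} we prove that critical elements have finite energy. A critical element is given by its Duhamel integral from either end of its lifespan. Comparing the two formulas is the double Duhamel technique \cite{Tao}, which was combined with the Huygens principle in \cite{KV11,DL,DLMM}. We make the comparison in the translation representation of Lax and Phillips \cite{LP}. No null plane meets both the future of the later core and the past of the earlier one, and this fact takes the place of the Huygens principle.

Section \ref{sec:cas} excludes critical elements of zero energy by a variant of Levine's concavity argument \cite{Lev}. It follows that the scale is essentially constant. In Section \ref{sec:rig} we average the virial identities in time, as is done for the energy-critical equation in \cite{DKM16}, and reach a contradiction.

\section{Preliminaries}

\subsection{Harmonic analysis}
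We write $B(x,R)$ for a closed disc and $\p=(\p_t,\nabla)$. The letters $M,N$ denote dyadic numbers. The smooth Littlewood--Paley multiplier $P_{\le N}$ equals $1$ on $|\xi|\le N$ and is supported in $|\xi|\le2N$. We set $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. We use Bernstein's inequalities and the embedding $\dot H^s\subset L^{p-1}$ freely. They give
\begin{equation}\label{sob}
\|P_{\le N}g\|_{L^\infty}\lesssim N^{1-s}\|g\|_{\dot H^s},\qquad
\|g\|_{L^2(B(x,R))}\lesssim R^s\|g\|_{\dot H^s}.
\end{equation}
We also need the following classical fact \cite{Str}.

\begin{lem}\label{half}
If $0\le\sigma<\frac12$, then multiplication by the indicator function of a half-line is bounded on $\dot H^\sigma(\R)$.
\end{lem}

\subsection{Strichartz estimates}
Let $S(t)$ be the free wave group, which is unitary on $\HH$. Inside a space-time Lebesgue norm, $S(t)\phi$ stands for its first component. Put
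\[
a=\frac{3p}{2+s},\qquad b=\frac{6p}{7-4s},\qquad X=L^a_tL^b_x,\qquad Y=L_t^{a/p}L_x^{b/p}.
\]
Note that $1<b/p<2$. The dual of $Y$ is $Y'=L_t^{6/\ga}L_x^{6/(4s-1)}$. A pair $(q,r)$ is admissible if $\frac2q+\frac1r\le\frac12$, and it corresponds to the regularity $1-\frac1q-\frac2r$. The pair $(a,b)$ has regularity $s$ and satisfies $\frac2a+\frac1b=\frac5{2p}<\frac12$. The pair defining $Y'$ is admissible and has regularity $1-s$. Since $p-1>4$, the pair $(p-1,\infty)$ can be used at a fixed frequency. The estimates of \cite{GV,KT,LS} therefore give the following.

\begin{prop}\label{str}
If $v_{tt}-\Delta v=G$ on an interval $J\ni t_0$, then, with all norms taken over $J$,
\begin{multline*}
\|\vec v\|_{L^\infty\HH}+\|v\|_X+\sup_M\Big(M^{-\frac1{p-1}}\|P_Mv\|_{L^{p-1}L^\infty}+M^{-\ga}\|\p P_Mv\|_{Y'}\Big)\\
\lesssim\|\vec v(t_0)\|_\HH+\|G\|_{Y+L^1\dot H^{s-1}} .
\end{multline*}
\end{prop}

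\subsection{Small data theory and perturbation theory}
By homogeneity,
\begin{equation}\label{f}
u\cdot f(u)=(p+1)F(u),\qquad |f(u)-f(v)|\lesssim(|u|+|v|)^{p-1}|u-v| .
\end{equation}
Hence $\|f(u)-f(v)\|_Y\lesssim(\|u\|_X+\|v\|_X)^{p-1}\|u-v\|_X$. The usual contraction argument, applied on finitely many subintervals where necessary, gives the next two statements.

\begin{prop}\label{small}
Every $\phi\in\HH$ is the data of a unique maximal solution $\vec u\in C(I;\HH)$, $I=(T_-,T_+)$, with $u\in X(J)$ for all compact $J\subset I$. If $\|u\|_{X([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters forward in time. There is $\eta_0>0$ such that if $\|\phi\|_\HH\le\eta_0$, then $I=\R$, $\|u\|_{X(\R)}\lesssim\|\phi\|_\HH$ and $\sup_t\|\vec u(t)\|_\HH\le2\|\phi\|_\HH$.
\end{prop}

\begin{lem}\label{pert}
Let $\vec v\in C(J;\HH)$ solve $v_{tt}-\Delta v+f(v)=G$ on $J\ni0$, with $\|v\|_{X(J)}\le B$. Let $\phi\in\HH$ and suppose that
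\[
\varepsilon:=\|G\|_{Y(J)}+\|S(t)(\phi-\vec v(0))\|_{X(J)}\le\varepsilon_0(B).
\]
Then the solution $u$ with data $\phi$ exists on $J$, and
\[
\|u-v\|_{X(J)}+\|\vec u-\vec v-S(t)(\phi-\vec v(0))\|_{L^\infty(J;\HH)}\le C(B)\varepsilon .
\]
\end{lem}

\begin{defn}
A closed disc is an \emph{$\eta$-core} of $\phi\in\HH$ if there is $\psi\in\HH$ with $\|\psi\|_\HH<\eta$ such that $\phi-\psi$ is supported in the disc.
\end{defn}

The norms of $X$ and $Y$ involve no derivatives, so they can be localized to cones. Finite speed of propagation then takes the following form.

\begin{lem}\label{fsp}
Let $\eta\le\eta_0$, and let $B(x_0,R)$ be an $\eta$-core of $\vec u(t_0)$, with $\psi$ as above. On the set $\{t\in I,\ |x-x_0|>R+|t-t_0|\}$, $u$ agrees with the global solution that has data $\psi$ at time $t_0$. In particular, $B(x_0,R+|t-t_0|)$ is a $2\eta$-core of $\vec u(t)$.
\end{lem}

\subsection{Conservation laws}
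For a function $w$, define
\begin{gather*}
e=\tfrac12|w_t|^2+\tfrac12|\nabla w|^2+F(w),\qquad \pi_j=-w_t\cdot\p_jw,\\
\Theta_{jk}=\p_jw\cdot\p_kw+\delta_{jk}\big(\tfrac12|w_t|^2-\tfrac12|\nabla w|^2-F(w)\big).
\end{gather*}
Suppose that $\vec w$ is continuous in time with values in $\HH\cap(\dot H^1\times L^2)$, and that $w_{tt}-\Delta w+f(w)=G\in L^1_{\rm loc}L^2$. Then $f(w)\in L^\infty_{\rm loc}L^2$, and mollification justifies
\begin{equation}\label{cons}
\p_te+\p_j\pi_j=G\cdot w_t,\qquad \p_t\pi_j+\p_k\Theta_{jk}=-G\cdot\p_jw .
\end{equation}

\section{Concentration compactness}\label{sec:cc}

Let $\Lambda(A)$ be the supremum of $\|u\|_{X(J)}$ over all compact intervals $J$ and all solutions with $\sup_J\|\vec u\|_\HH\le A$. We shall show that $\Lambda(A)<\infty$ for all $A$. From now until the end of Section \ref{sec:rig}, assume to the contrary that
\[
A_c:=\sup\{A:\Lambda(A)<\infty\}<\infty .
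\]

\begin{defn}
A \emph{critical element} is a maximal solution with $\sup_I\|\vec u\|_\HH\le A_c$ whose $X$ norm is infinite near both ends of $I$. We write $\CC\subset\HH$ for the set of data of critical elements.
\end{defn}

The set $\CC$ is invariant under the flow and under \eqref{sym}. Its elements have norm larger than $\eta_0$.

We use the profile decomposition of Bahouri and G\'erard \cite{BG}; see \cite{FV} for general Sobolev exponents. Beyond Hilbert space arguments, its proof needs only the inequality
\[
\|S(t)\phi\|_X\lesssim\|\phi\|_\HH^{1-\theta}\big(\sup_NN^{s-1}\|P_NS(t)\phi\|_{L^\infty_{t,x}}\big)^\theta
\]
for some $\theta>0$. Since $\frac2a+\frac1b<\frac12$, this follows by interpolating $X$ between $L^\infty L^{p-1}$ and another admissible space, and applying the refined Sobolev inequality.

\begin{prop}\label{prof}
Let $\phi_n$ be bounded in $\HH$. Along a subsequence, there are free waves $V^j$ and parameters $(\la_n^j,t_n^j,x_n^j)$ such that, for every $l$,
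\[
S(t)\phi_n=\sum_{j\le l}\vec V_n^j(t)+\vec w_n^{\,l}(t),\qquad
V_n^j=(\la_n^j)^{s-1}V^j\Big(\frac{t-t_n^j}{\la_n^j},\frac{x-x_n^j}{\la_n^j}\Big),
\]
and the following hold.
\begin{enumerate}
\item For $i\ne j$, $|\log(\la_n^i/\la_n^j)|+(|t_n^i-t_n^j|+|x_n^i-x_n^j|)/\la_n^j\to\infty$.
\item For $j\le l$, $w_n^l$ tends weakly to zero once the $j$th transformation is undone.
\item $\lim_l\limsup_n\|w_n^l\|_{X(\R)}=0$ and $\sum_j\|\vec V^j\|_\HH^2\le\limsup_n\|\phi_n\|_\HH^2$.
\end{enumerate}
\end{prop}

\begin{lem}\label{PS}
Let $u_n$ be solutions on compact intervals $[a_n,b_n]\ni0$, with $\limsup_n\sup_t\|\vec u_n(t)\|_\HH\le A_c$. Suppose that their $X$ norms on $[a_n,0]$ and on $[0,b_n]$ tend to infinity. Then, modulo \eqref{sym}, a subsequence of $\vec u_n(0)$ converges to an element of $\CC$.
\end{lem}

\begin{proof}
We follow \cite{KM10,KV10}. Decompose $\vec u_n(0)$ by Proposition \ref{prof}. We may assume that for each $j$, either $t_n^j=0$ or $-t_n^j/\la_n^j\to\pm\infty$. Let $U^j$ be the solution to \eqref{eq} that matches $V^j$ at time $0$ or $\pm\infty$ accordingly, and let $U_n^j$ be its rescaling. There is $l_0$ such that $\|U^j\|_{X(\R)}\lesssim\|\vec V^j\|_\HH$ for $j>l_0$.

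Suppose that $c_n\in[0,b_n]$, and that $\|U_n^j\|_{X([0,c_n])}$ is bounded in $n$ for each $j\le l_0$. By (1), we have $|U_n^i|^{p-1}|U_n^j|\to0$ in $Y([0,c_n])$ for $i\ne j$. Since $a,b\ge2$, we also have $\|\sum_{j\le l}U_n^j\|_X^2\le\sum_{j\le l}\|U_n^j\|_X^2+o(1)$ on this interval. So Lemma \ref{pert} applies to $\sum_{j\le l}U_n^j+w_n^l$. It shows that $\|u_n\|_{X([0,c_n])}$ is bounded, and that
\[
\lim_l\limsup_n\Big\|\vec u_n-\sum_{j\le l}\vec U_n^j-\vec w_n^{\,l}\Big\|_{L^\infty([0,c_n];\HH)}=0 .
\]
Let $t_n\in[0,c_n]$. By continuity or by scattering, along a subsequence $\vec U^j$ is within $o(1)$ of a fixed free wave at the times $(t_n-t_n^j)/\la_n^j$. Hence (1) and (2) give
\begin{equation}\label{dec}
\|\vec u_n(t_n)\|_\HH^2=\sum_{j\le l}\|\vec U_n^j(t_n)\|_\HH^2+\|\vec w_n^{\,l}\|_\HH^2+o(1)
\end{equation}
as $n\to\infty$ and then $l\to\infty$.

For an integer $k$, let $c_n^k$ be the first time $c$ with $\max_{j\le l_0}\|U_n^j\|_{X([0,c])}=k$. By the previous paragraph, $c_n^k<b_n$ for large $n$. After relabeling, there are infinitely many $k$ for which $j=1$ attains the maximum for infinitely many $n$. Given $A<A_c$, take such a $k$ with $k>\Lambda(A)$. Then $\|\vec U_n^1(t_n)\|_\HH>A$ for some $t_n\in[0,c_n^k]$, so \eqref{dec} gives
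\[
\inf_t\|\vec U^j(t)\|_\HH^2\le A_c^2-A^2\qquad(j\ne1).
\]
Letting $A\to A_c$ and using Proposition \ref{small}, we find that $U^j=0$ for $j\ne1$. In the same way, $\|\vec w_n^{\,1}\|_\HH\to0$ along a subsequence.

If $-t_n^1/\la_n^1\to\pm\infty$, then $S(t)\vec u_n(0)$ tends to zero in $X$ on one of the two half-lines. By Lemma \ref{pert}, this contradicts the hypothesis. So $\vec u_n(0)$ converges modulo \eqref{sym}. By Lemma \ref{pert} again, the limit belongs to $\CC$.
\end{proof}

\begin{prop}\label{crit}
There is a nonempty compact set $\KK\subset\CC$ such that every element of $\CC$ is the image of an element of $\KK$ under \eqref{sym}.
\end{prop}

\begin{proof}
Since $\Lambda(A_c+\frac1n)=\infty$, Lemma \ref{PS} shows that $\CC$ is nonempty. It also shows that $\CC$ is sequentially compact modulo \eqref{sym}. By Lemma \ref{pert}, $\CC$ is closed. Choose finitely many $\phi_i\in\CC$ such that every orbit of \eqref{sym} in $\CC$ passes within $\eta_0/2$ of some $\phi_i$. Let $\KK$ be the set of elements of $\CC$ at distance at most $\eta_0/2$ from some $\phi_i$.

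Any sequence in $\KK$ has a subsequence that converges after suitable symmetries are applied. If the parameters of these symmetries left every compact set, the subsequence would tend weakly to zero. This is impossible, because $\|\phi_i\|_\HH>\eta_0$. Hence $\KK$ is compact.
\end{proof}

For each critical element, we fix $\la(t)$ and $x(t)$ such that $\vec u(t)$ is the image of an element of $\KK$ under \eqref{sym} with these parameters. No continuity in $t$ is needed. Implicit constants may now depend on $A_c$ and $\KK$.

\begin{lem}\label{facts}
Every critical element has the following properties.
\begin{enumerate}
\item[(a)] For each $\eta>0$ there is $C(\eta)$ such that $B(x(t),C(\eta)\la(t))$ is an $\eta$-core of $\vec u(t)$, and $\|P_{>N}\vec u(t)\|_\HH\le\eta$ whenever $N\la(t)\ge C(\eta)$.
\item[(b)] $|x(t)-x(t')|\le|t-t'|+C\la(t)+C\la(t')$.
\item[(c)] If $T_+<\infty$, then $\vec u(t)$ is supported in a disc of radius $T_+-t$.
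\item[(d)] $S(-t)\vec u(t)\rightharpoonup0$ in $\HH$ as $t\to T_\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the compactness of $\KK$.

For (b), note that there is $R_*$ such that every $\eta_0/2$-core of an element of $\KK$ meets $B(0,R_*)$. Otherwise a weak limit would produce an element of $\KK$ of norm at most $\eta_0/2$. Apply this at time $t'$ to the core furnished by (a) at time $t$ and Lemma \ref{fsp}.

For (c), the lifespans of the elements of $\KK$ are bounded below, so $\la(t')\lesssim T_+-t'$. By (b), $x(t')$ converges as $t'\to T_+$. Now apply (a) at time $t'$ and Lemma \ref{fsp}, and let $t'\to T_+$ and then $\eta\to0$.

For (d), let $t_n\to T_+$. By compactness, $S(-t_n)\vec u(t_n)\rightharpoonup0$ unless $t_n$, $x(t_n)$ and $\log\la(t_n)$ are all bounded along a subsequence. In that case $T_+<\infty$ and $\la(t_n)\gtrsim1$, which contradicts $\la(t_n)\lesssim T_+-t_n$. The argument at $T_-$ is the same.
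\end{proof}

\section{No propagation at the speed of light}\label{sec:lum}

\begin{prop}\label{sep}
For every critical element there are times $t_-<t_+$ in $I$, and $\eta_0$-cores $B(x_\pm,R_\pm)$ of $\vec u(t_\pm)$, such that
\begin{equation}\label{gap}
|x_+-x_-|+R_++R_-<t_+-t_- .
\end{equation}
\end{prop}

\subsection{Reduction to a travelling solution}
We first show that a very accurate core can be shrunk by a definite amount.

\begin{lem}\label{shrink}
There are $\eta_1\in(0,\eta_0)$ and $c>0$ with the following property. If $B(x_0,R)$ is an $\eta_1$-core of some $\phi\in\KK$, then $R>c$ and $B(x_0,R-c)$ is an $\eta_0$-core of $\phi$.
\end{lem}

\begin{proof}
Suppose that this fails with $\eta_1=c=1/n$, for discs $B(x_n,R_n)$ and elements $\phi_n\to\phi\in\KK$. Let $d_n(x)=|x-x_n|-R_n$. Along a subsequence, $d_n$ converges locally uniformly to a limit $d$, possibly identically $\pm\infty$, and $\phi$ is supported in $\{d\le0\}$. A nonzero element of $\HH$ cannot be supported at a point. So this set is a disc of positive radius, a half-plane or the plane, and its interior is $\{d<0\}$.

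Contract $\phi$ slightly toward an interior point, and then cut it off at a large distance. This gives $\phi'$ with compact support in $\{d<0\}$ and $\|\phi-\phi'\|_\HH<\eta_0/2$. For large $n$, the nonzero pair $\phi'$ is supported in $\{d_n\le-1/n\}$, and $\|\phi_n-\phi'\|_\HH<\eta_0$. This is a contradiction.
\end{proof}

\begin{lem}\label{trav}
Suppose that Proposition \ref{sep} fails for a critical element $u$. Then $I=\R$ and, after rescaling,
\begin{equation}\label{lum}
\la(t)\simeq1,\qquad \big||x(t)-x(t')|-|t-t'|\big|\lesssim1\qquad\text{for all }t,t'.
\end{equation}
\end{lem}

\begin{proof}
Let $C_1=C(\eta_1/2)$ and $t\ne t'$. The disc $B(x(t),C_1\la(t))$ is an $\eta_1/2$-core of $\vec u(t)$. By Lemmas \ref{fsp} and \ref{shrink}, the concentric disc of radius $C_1\la(t)+|t-t'|-c\la(t')$ is an $\eta_0$-core of $\vec u(t')$. Since \eqref{gap} fails for these two discs, $c\la(t')\le2C_1\la(t)$. So $\la$ is bounded above and below, and hence $I=\R$.

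The failure of \eqref{gap} for $B(x(t),C_1\la(t))$ and $B(x(t'),C_1\la(t'))$ gives the lower bound on $|x(t)-x(t')|$. Lemma \ref{facts}(b) gives the upper bound.
\end{proof}

\subsection{A long-time estimate}
Fix $\beta\in(\ga,1)$.

\begin{lem}\label{LT}
Let $u$ be a critical element with $\la(t)\simeq1$. There is $\kappa>0$ such that the following holds for all large $N$. If $J$ is an interval with $|J|\le\kappa N^\beta$, $w=P_{\le N}u$, and $G=w_{tt}-\Delta w+f(w)$, then
\[
\int_J\int_{\R^2}|G|\,|\p w|\,dx\,dt\lesssim N^\ga .
\]
\end{lem}

\begin{proof}
With all norms taken over $J$, define
\[
Z_N(J)=\|P_{>N}u\|_X+\sup_{M>N}\Big(M^{-\frac1{p-1}}\|P_Mu\|_{L^{p-1}L^\infty}+M^{-\ga}\|\p P_Mu\|_{Y'}\Big).
\]
Let $\eta>0$ be small. Choose $N_0\ge1$ so that $\|P_{>N/2}\vec u(t)\|_\HH\le\eta^2$ for all $t$ and all $N\ge N_0$. By Proposition \ref{str},
\begin{equation}\label{Z}
Z_N(J)\lesssim\eta^2+\|P_{>N/2}f(u)\|_{Y+L^1\dot H^{s-1}}\qquad(N\ge N_0).
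\end{equation}
We claim that, if $\kappa=\kappa(\eta,N_0)$ is small, then
\begin{equation}\label{ind}
Z_N(J)\le\eta\qquad\text{whenever }N\ge N_0\text{ and }|J|\le\kappa N^\beta .
\end{equation}
In the proof of the claim, implicit constants do not depend on $\eta$, $N_0$ or $\kappa$.

By compactness, $\|u\|_{X(J)}\le\eta$ for $|J|\le\kappa N_0^\beta$ if $\kappa$ is small. So \eqref{Z} gives \eqref{ind} for $N=N_0$. Now let $N>N_0$, and assume \eqref{ind} at all smaller frequencies. For $N_0<M\le N$, split $J$ into $O((N/M)^\beta)$ intervals on which $Z_{M/2}\le\eta$. Since $\beta<1$, this and \eqref{sob} give
\[
\|w\|_{L^{p-1}L^\infty}\lesssim(\kappa N)^{\frac1{p-1}}N_0^{1-s}+\eta\sum_{N_0<M\le N}\Big(\frac NM\Big)^{\frac\beta{p-1}}M^{\frac1{p-1}}\lesssim\eta N^{\frac1{p-1}}
\]
for small $\kappa$. The case $M=N$ also gives $\|z\|_X\lesssim\eta$ for $z=P_{>N}u$.

By \eqref{f}, we can write $f(u)=f(w)+G_1+G_2$ with $|G_1|\lesssim|w|^{p-1}|z|$ and $|G_2|\lesssim|z|^p$. We have $\|\p w\|_{L^\infty L^2}\lesssim N^{1-s}$ and $\|z\|_{L^\infty L^2}\lesssim N^{-s}$. Therefore
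\begin{equation}\label{pieces}
N^{-1}\|\nabla f(w)\|_{L^1L^2}+\|G_1\|_{L^1L^2}\lesssim\eta^{p-1}N^{1-s},\qquad\|G_2\|_Y\lesssim\eta^p .
\end{equation}
By \eqref{Z} and Bernstein's inequality, $Z_N(J)\lesssim\eta^2+\eta^{p-1}$. This proves \eqref{ind} if $\eta$ is small.

Now fix $\eta$, $N_0$ and $\kappa$. The same subdivision gives
\[
\|\p w\|_{Y'}\lesssim N^{\beta\ga/6}+\sum_{N_0<M\le N}(N/M)^{\beta\ga/6}M^\ga\lesssim N^\ga .
\]
Finally, $G=P_{>N}f(w)-P_{\le N}G_1-P_{\le N}G_2$. By \eqref{pieces}, the first two terms are $O(N^{1-s})$ in $L^1L^2$, and the third is $O(1)$ in $Y$. Pairing them with $\p w$ in $L^\infty L^2$ and $Y'$ respectively proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{sep}}
Suppose that the proposition fails, so that \eqref{lum} holds. We may take $x(0)=0$. Let $N$ be large, and set $T=\kappa N^\beta$ and $\om_N=x(T)/|x(T)|$. For $0\le t\le T$, \eqref{lum} gives
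\[
t+C\ge x(t)\cdot\om_N\ge|x(T)|-|x(T)-x(t)|\ge t-C .
\]
Let $w=P_{\le N}u$ and $L=\p_t+\om_N\cdot\nabla$. The potential cancels in the identity
\[
e-2\om_N\cdot\pi+\Theta(\om_N,\om_N)=|Lw|^2 .
\]
Writing $\sigma=x\cdot\om_N-t$, we obtain from \eqref{cons}
\[
\frac d{dt}\int(\arctan\sigma)(e-\om_N\cdot\pi)\,dx=-\int\frac{|Lw|^2}{1+\sigma^2}\,dx+\int(\arctan\sigma)\,G\cdot Lw\,dx .
\]
The integral on the left is $O(N^\ga)$, because $\|\p w\|_2^2\lesssim N^\ga$ and $\|w\|_{p+1}^{p+1}\le\|w\|_\infty^2\|w\|_{p-1}^{p-1}\lesssim N^\ga$. Since $|\sigma|\le|x-x(t)|+C$, Lemma \ref{LT} yields
\[
\frac1T\int_0^T\int\frac{|Lw|^2}{1+|x-x(t)|^2}\,dx\,dt\lesssim N^{\ga-\beta}\to0 .
\]

Choose $\delta>0$ smaller than the forward lifespan of every element of the closure of $\{\vec u(t,\cdot+x(t))\}$. There are times $t_N$ such that the double integral above, taken over $[t_N,t_N+\delta]\times\R^2$, tends to zero. Along a subsequence, $\om_N\to\om$, and $\vec u(t_N+\cdot,x(t_N)+\cdot)$ converges in $C([0,\delta];\HH)$ to a critical element $\vec U$. It satisfies $(\p_t+\om\cdot\nabla)U=0$ on $(0,\delta)\times\R^2$.

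Rotate so that $\om=(1,0)$. Then $U(t,x)=g(x_1-t,x_2)$, and \eqref{eq} becomes
\[
\p_2^2g=f(g).
\]
Moreover $g\in L^b(\R^2)$, because $U\in X([0,\delta])$. Recall that $b>p$. For almost every $x_1$, the function $y=g(x_1,\cdot)$ lies in $L^b(\R)$ and solves $y''=f(y)$. The $L^1$ norms of $y$ and $y''$ on unit intervals tend to zero at infinity, so $y,y'\to0$ there. The conserved quantity $\frac12|y'|^2-F(y)$ therefore vanishes, and \eqref{f} gives
\[
(|y|^2)''=2|y'|^2+2(p+1)F(y)=(p+3)|y'|^2\ge0 .
\]
A convex function that tends to zero at both ends is zero. Thus $U=0$, a contradiction. \qed

\section{Additional regularity for critical elements}\label{sec:reg}

\begin{thm}\label{reg}
For $\phi\in\KK$ and $N\ge1$ we have $\|P_N\phi\|_{\dot H^1\times L^2}\lesssim N^{1-2s}$. In particular, $\KK$ is compact in $\HH\cap(\dot H^1\times L^2)$.
\end{thm}

\subsection{A linear estimate}
Given times $t_\pm$ and discs $B(x_\pm,R_\pm)$, define
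\[
\mathcal J_\pm=\{(t,x):\ \pm(t-t_\pm)\ge0,\ |x-x_\pm|\le R_\pm+|t-t_\pm|\},\qquad
D=(I\times\R^2)\setminus(\mathcal J_+\cup\mathcal J_-).
\]
The next lemma bounds a solution without using the size of its source inside $\mathcal J_\pm$.

\begin{lem}\label{two}
Let $\vec v\in C(I;\HH)$ solve $v_{tt}-\Delta v=G$, where $G\in Y(J)$ for every compact $J\subset I$. Suppose that $S(-t)\vec v(t)\rightharpoonup0$ at both ends of $I$. If $t_\pm\in I$ and \eqref{gap} holds, then
\[
\|\vec v(t_+)\|_\HH+\|\one_Dv\|_X\le C\|\one_DG\|_Y,
\]
where $C$ depends only on $p$.
\end{lem}

\begin{proof}
For $\phi=(\phi_0,\phi_1)\in\HH$, let $\RR\phi(\sigma,\om)$ be the function on $\R\times\mathbb S^1$ whose Fourier transform in $\sigma$ is
\[
\hat\phi_1(k\om)-ik\hat\phi_0(k\om),\qquad k\in\R .
\]
By polar coordinates and the parallelogram law, $\RR$ is a constant multiple of an isometry from $\HH$ into $L^2_\om\dot H^{s-1/2}_\sigma$. Moreover $\RR(S(t)\phi)(\sigma,\om)=\RR\phi(\sigma-t,\om)$. By the Fourier slice theorem, for bounded compactly supported $g$,
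\begin{equation}\label{slice}
\RR\big(S(-t)(0,g)\big)(\sigma,\om)=\int_{\{x\cdot\om-t=\sigma\}}g .
\end{equation}

On $\mathcal J_+$ we have $x\cdot\om-t\le\sigma_+(\om):=x_+\cdot\om+R_+-t_+$. On $\mathcal J_-$ we have $x\cdot\om-t\ge x_-\cdot\om-R_--t_-$, and this exceeds $\sigma_+(\om)$ by \eqref{gap}. Let $\Pi$ be multiplication by $\one_{\{\sigma>\sigma_+(\om)\}}$. It is bounded on $L^2_\om\dot H_\sigma^{s-1/2}$ by Lemma \ref{half}. By \eqref{slice}, density and Proposition \ref{str}, for every compact $J\subset I$,
\[
\Pi\RR\int_JS(-t)(0,\one_{\mathcal J_+}G)\,dt=0,\qquad
(1-\Pi)\RR\int_JS(-t)(0,\one_{\mathcal J_-}G)\,dt=0 .
\]

Let $\phi=S(-t_+)\vec v(t_+)$. By hypothesis, we have the two weak limits
\[
\phi=-\lim_{T\to\sup I}\int_{t_+}^TS(-t)(0,G)\,dt=\lim_{T\to\inf I}\int_T^{t_+}S(-t)(0,G)\,dt .
\]
Apply $\Pi\RR$ to the first formula and $(1-\Pi)\RR$ to the second. In each case only $\one_DG$ contributes. Proposition \ref{str} and weak lower semicontinuity then give $\|\phi\|_\HH\lesssim\|\one_DG\|_Y$.

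The set $\mathcal J_+$ contains its causal future, and $\mathcal J_-$ contains its causal past. So on $D$, $v$ agrees with the solution that has data $\vec v(t_+)$ at time $t_+$ and source $\one_DG$. Proposition \ref{str} now bounds $\|\one_Dv\|_X$.
\end{proof}

\subsection{Proof of Theorem \ref{reg}}
Let $\phi\in\KK$, let $u$ be its solution, and take $t_\pm$ and $B(x_\pm,R_\pm)$ from Proposition \ref{sep}. Let $D_0$ be the corresponding region. Define $\tilde u$ to be $u$ on $[t_-,t_+]$. For $t>t_+$ and for $t<t_-$, define it to be the small global solution that Lemma \ref{fsp} attaches to the respective core. Then $\tilde u\in X(\R)$, and $u=\tilde u$ on $D_0$.

Choose $\rho\in(0,1)$ so that \eqref{gap} still holds with the radii $R_\pm+\rho$, and let $D$ be the region defined by the enlarged discs. For $|h|\le\rho$, put $u^h(t,x)=u(t,x+h)$ and $v=u^h-u$. Then $v_{tt}-\Delta v=G$ with $G=f(u)-f(u^h)$, and
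\[
|\one_DG|\lesssim(|\tilde u|+|\tilde u^h|)^{p-1}|\one_Dv| .
\]
In particular $\|\one_DG\|_Y<\infty$. By Lemma \ref{facts}(d), Lemma \ref{two} applies to $v$.

Given $\eta>0$, there is $B$ such that
\begin{equation}\label{split}
|\tilde u|\le B\,\one_{\{|t|+|x|\le B\}}+r,\qquad\|r\|_{X(\R)}<\eta .
\end{equation}
We have $\|v\|_{L^\infty L^2}\lesssim|h|^s\|u\|_{L^\infty\dot H^s}\lesssim|h|^s$. Since $b/p<2$, H\"older's inequality and Lemma \ref{two} give
\[
\|\one_DG\|_Y\le C_B|h|^s+C\eta^{p-1}\|\one_Dv\|_X\le C_B|h|^s+C'\eta^{p-1}\|\one_DG\|_Y .
\]
We fix $\eta$ small and absorb the last term. Then Lemma \ref{two} gives $\|\vec v(t_+)\|_\HH\lesssim_B|h|^s$. Applying Lemma \ref{pert} between the times $t_+$ and $0$, we obtain
\begin{equation}\label{diff}
\|\phi(\cdot+h)-\phi\|_\HH\le C|h|^s\qquad\text{for small }|h| .
\end{equation}

These constants are locally uniform in $\phi$. Indeed, by Lemma \ref{pert}, the same times and discs work for all nearby elements of $\KK$, and $\tilde u$ can be chosen to depend continuously on the data in $X(\R)$. So \eqref{split} holds with the same $B$. By compactness, \eqref{diff} is uniform on $\KK$.

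Take $h$ of length comparable to $1/N$ along each coordinate axis. By Plancherel's theorem, \eqref{diff} gives $\|P_N\phi\|_\HH\lesssim N^{-s}$, which is the stated estimate. Since $s>\frac12$, the high frequency tails in $\dot H^1\times L^2$ are uniformly small. As $P_{\le N}$ maps $\HH$ boundedly into $\dot H^1\times L^2$, compactness follows. \qed

\medskip

Since $\dot H^s\cap\dot H^1\subset L^{p+1}$, the energy is finite and continuous on $\KK$. On a compact time interval, $\la(t)$ is bounded above and below. So every critical element is continuous in $\dot H^1\times L^2$ and satisfies \eqref{cons} with $G=0$. It conserves $E$ and the momentum $\mathbf p=\int\pi\,dx$. By scaling and compactness,
\begin{equation}\label{tails}
\|\p u(t)\|_2^2\simeq\la(t)^{-\ga},\qquad
\lim_{R\to\infty}\sup_t\la(t)^\ga\int_{|x-x(t)|\ge R\la(t)}\big(|\p u|^2+|u|^{p+1}\big)dx=0 .
\end{equation}
We write $K=\|u_t\|_2^2$, $W=\|\nabla u\|_2^2$ and $V=\int F(u)\,dx$. We shall also use the identity
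\begin{equation}\label{lag}
\p_t(u\cdot u_t)-\p_j(u\cdot\p_ju)=|u_t|^2-|\nabla u|^2-(p+1)F(u).
\end{equation}

\section{No energy cascade}\label{sec:cas}

\begin{lem}\label{zero}
No critical element has zero energy.
\end{lem}

\begin{proof}
Suppose that $E=0$. Then
\begin{equation}\label{pos}
K-W-(p+1)V=\tfrac{p+3}2K+\tfrac{p-1}2W .
\end{equation}

Assume first that $T_+<\infty$. By Lemma \ref{facts}(c) and \eqref{sob}, $\mu(t):=\|u(t)\|_2^2\lesssim(T_+-t)^{2s}$. By \eqref{lag} and \eqref{pos}, $\mu''=(p+3)K+(p-1)W>0$. Being nonnegative and strictly convex with limit zero at $T_+$, $\mu$ is positive. Also $(\mu')^2\le4\mu K\le\mu\mu''$, so $\log\mu$ is convex. But a convex function cannot tend to $-\infty$ at a finite time. The case $T_->-\infty$ is the same. Hence all critical elements of zero energy are global.

Next we show that $\la(t)=o(t)$ as $t\to\infty$. Suppose that $\la(t_n)\ge ct_n$ with $t_n\to\infty$. Translate $u$ by $(t_n,x(t_n))$ and rescale it by $\la(t_n)$. A subsequence of the new data converges to an element of $\KK$ of zero energy, whose solution is global. By Lemma \ref{pert}, the rescaled solutions converge in $C([-1/c,0];\HH)$. So the rescaled copies of $\vec u(0)$ have a nonzero strong limit point. This is impossible, since $\la(t_n)\to\infty$ forces them to tend weakly to zero.

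By Lemma \ref{facts}(b), $|x(t)|\le t+o(t)$. Fix $\chi\in C_0^\infty(B(0,3))$ with $\chi=1$ on $B(0,2)$, and set
\[
y(t)=\int\chi(x/t)\,u\cdot u_t\,dx .
\]
By \eqref{sob} and \eqref{tails}, $|y|\lesssim t^s\la^{-\ga/2}$. When we differentiate $y$, the terms in which a derivative falls on the cutoff are $O(t^{s-1}\la^{-\ga/2})$. This is $o(\la^{-\ga})$, since $s-1=-\ga/2$ and $\la=o(t)$. By \eqref{tails}, \eqref{lag} and \eqref{pos}, it follows that
\[
y'(t)\gtrsim\la(t)^{-\ga}\qquad\text{for large }t .
\]
Since $\la=o(t)$ and $\ga<1$, this implies $y(t)/t^{1-\ga}\to+\infty$. On the other hand, it also implies $y'\gtrsim t^{-2s}y^2$. Integrating $-(1/y)'\gtrsim t^{-2s}$ from $t$ to $\infty$ gives $y(t)\lesssim t^{2s-1}=t^{1-\ga}$, a contradiction.
\end{proof}

\begin{prop}\label{sol}
Every critical element is global, has $E\ne0$, and satisfies $\la(t)\simeq1$ after rescaling.
\end{prop}

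\begin{proof}
By Theorem \ref{reg} and Lemma \ref{zero}, $|E|\simeq1$ on $\KK$. So $|E(\vec u)|\simeq\la(t)^{-\ga}$, and $E(\vec u)$ does not depend on $t$. Global existence follows because $\la$ is bounded below.
\end{proof}

\section{Rigidity via virial identities}\label{sec:rig}

\begin{prop}\label{rig}
There is no critical element with the properties listed in Proposition \ref{sol}.
\end{prop}

\begin{proof}
We may assume that $x(0)=0$, so $|x(t)|\le t+C$ for $t\ge0$. Let $\chi_T(x)=\chi(x/T)$, with $\chi$ as above. By \eqref{tails}, the following hold as $T\to\infty$, uniformly for $t\in[0,T]$:
\[
\int_{|x|\ge2T}\big(|\p u|^2+|u|^{p+1}\big)=o(1),\qquad
\int|\chi_T|\,|x-x(t)|\big(|\p u|^2+|u|^{p+1}\big)=o(T).
\]
Integrate the first identity in \eqref{cons} against $x\chi_T$ over $[0,T]\times\R^2$. This gives $Ex(T)=T\mathbf p+o(T)$. Hence
\[
x(T)=\ell T+o(T),\qquad\text{where }\ell=\mathbf p/E\text{ and }|\ell|\le1 .
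\]

Choose $T_n\to\infty$ so that the averages over $[0,T_n]$ of $K$, $V$ and $\int\p_ju\cdot\p_ku\,dx$ all converge, and write $\langle\cdot\rangle$ for the limiting average. Integrate the second identity in \eqref{cons} against $x_k\chi_T$, and \eqref{lag} against $\chi_T$. In the latter, the boundary terms and the term containing $\nabla\chi_T$ are $O(T^s)$ by \eqref{sob}. We obtain
\[
\Big\langle\int\Theta_{jk}\Big\rangle=E\ell_j\ell_k,\qquad\langle K-W\rangle=(p+1)\langle V\rangle .
\]
Set $\Gamma=\langle\frac12(K-W)-V\rangle$. The second identity says that $\langle K-W\rangle=(2+\ga)\Gamma$. The first, with the definitions of $E$ and $\mathbf p$, says that
\begin{equation}\label{gram}
\Big\langle\int\p_ju\cdot\p_ku\Big\rangle=E\ell_j\ell_k-\Gamma\delta_{jk},\qquad
\int u_t\cdot\p_ju=-E\ell_j,\qquad\langle K\rangle=E+\Gamma .
\end{equation}
Taking the trace gives $\langle K-W\rangle=E(1-|\ell|^2)+3\Gamma$, and therefore
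\begin{equation}\label{trace}
E(1-|\ell|^2)=(\ga-1)\Gamma .
\end{equation}
Let $\nu$ be a unit vector orthogonal to $\ell$. By \eqref{gram} and \eqref{trace},
\[
\big\langle\|\nu\cdot\nabla u\|_2^2\big\rangle=-\Gamma,\qquad
\big\langle\|u_t+\ell\cdot\nabla u\|_2^2\big\rangle=\ga(1-|\ell|^2)\Gamma .
\]
If $|\ell|<1$, these two identities force $\Gamma=0$. If $|\ell|=1$, then $\Gamma=0$ by \eqref{trace}. In both cases $\langle\|\nu\cdot\nabla u\|_2^2\rangle=0$.

So for a small fixed $\delta>0$ there are times $t_n$ with $\int_{t_n}^{t_n+\delta}\|\nu\cdot\nabla u\|_2^2\,dt\to0$. A subsequence of $\vec u(t_n+\cdot,x(t_n)+\cdot)$ converges in $C([0,\delta];\HH)$ to a critical element $\vec U$, and $\nu\cdot\nabla U=0$ on $[0,\delta]\times\R^2$. Since $U(t)\in L^{p-1}(\R^2)$, it follows that $U=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

If $A_c$ were finite, Proposition \ref{crit} would produce a critical element. By Proposition \ref{sep}, every critical element has timelike separated cores, and so by Theorem \ref{reg} the set $\KK$ is compact in the energy space. Proposition \ref{sol} then shows that a critical element is global, has nonzero energy and evolves at a fixed scale. Proposition \ref{rig} excludes this. Hence $\Lambda(A)<\infty$ for every $A$.

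Now let $u$ satisfy \eqref{bdd}. Then $\|u\|_{X([0,T_+))}\le\Lambda(A)$. By Proposition \ref{small}, $T_+=\infty$ and $u$ scatters. The pair $q=r=3(p-1)/2$ is admissible and has regularity $s$, so the Strichartz estimate bounds the norm in the theorem by $C(A+\Lambda(A)^p)$. The statement for negative times follows by time reversal. \qed

\begin{thebibliography}{99}

\bibitem{BG} H. Bahouri and P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. 121 (1999).

\bibitem{Bul} A. Bulut, \emph{Global well-posedness and scattering for the defocusing energy-supercritical cubic nonlinear wave equation}, J. Funct. Anal. 263 (2012).

\bibitem{D12} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$}, J. Amer. Math. Soc. 25 (2012).

\bibitem{D21} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, Duke Math. J. 170 (2021).

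\bibitem{DL} B. Dodson and A. Lawrie, \emph{Scattering for the radial 3D cubic wave equation}, Anal. PDE 8 (2015).

\bibitem{DLMM} B. Dodson, A. Lawrie, D. Mendelson and J. Murphy, \emph{Scattering for defocusing energy subcritical nonlinear wave equations}, Anal. PDE 13 (2020).

\bibitem{DKM14} T. Duyckaerts, C. Kenig and F. Merle, \emph{Scattering for radial, bounded solutions of focusing supercritical wave equations}, Int. Math. Res. Not. (2014).

\bibitem{DKM16} T. Duyckaerts, C. Kenig and F. Merle, \emph{Solutions of the focusing nonradial critical wave equation with the compactness property}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016).

\bibitem{FV} L. Fanelli and N. Visciglia, \emph{The lack of compactness in the Sobolev--Strichartz inequalities}, J. Math. Pures Appl. 99 (2013).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. 133 (1995).

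\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM08} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).

\bibitem{KM10} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{KM11} C. Kenig and F. Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer. J. Math. 133 (2011).

\bibitem{KSV} R. Killip, B. Stovall and M. Visan, \emph{Blowup behaviour for the nonlinear Klein--Gordon equation}, Math. Ann. 358 (2014).

\bibitem{KV10} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).

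\bibitem{KV11} R. Killip and M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem{LP} P. Lax and R. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem{Lev} H. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974).

\bibitem{LS} H. Lindblad and C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).

\bibitem{Rod} C. Rodriguez, \emph{Scattering for radial energy-subcritical wave equations in dimensions 4 and 5}, Comm. Partial Differential Equations 42 (2017).

\bibitem{Shen} R. Shen, \emph{On the energy subcritical, nonlinear wave equation in $\R^3$ with radial data}, Anal. PDE 6 (2013).

\bibitem{Str} R. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. 16 (1967).

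\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{WY} D. Wei and S. Yang, \emph{On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$}, Anal. PDE 15 (2022).

\end{thebibliography}

\end{document}
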